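# Pinned Variational Estimation for Dense Models of Network Formation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a variational estimator for dense exponential random graph models (ERGMs) with covariates that yields valid inference from a single network at every parameter value. The method conditions on a vanishing random fraction of the dyads, solves the mean-field equations for the remaining ones, and adds two explicit corrections. The resulting objective matches the exact conditional log-likelihood ratio up to $o(1)$ near the true parameter. The estimator takes polynomial time. Under a rank condition, which always holds for edges, two-stars and triangles with non-collinear covariates, it is consistent and its confidence sets have asymptotically exact coverage. This holds uniformly over bounded sets of parameters, including critical points, phase coexistence, and directions in which the limiting likelihood is flat. When the mean-field problem has a well-separated maximizer, the estimator is asymptotically equivalent to maximum likelihood. The uncorrected mean-field estimator, by contrast, can be inconsistent or have a bias as large as its standard error.

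*Keywords: network formation, exponential random graphs, variational inference, uniform inference, weak identification*

## 1. Introduction

Exponential random graph models describe networks whose links depend on one another. In economics they are the long-run outcome of link formation games, and their parameters measure homophily and the value of popular or common friends (Mele, 2017). A researcher usually has one network and wants estimates with standard errors. We provide them for dense ERGMs with covariates, whatever the sign and strength of the externalities.

There are three obstacles. The likelihood contains a sum over all networks, and the Markov chains used to approximate it can take exponential time to mix (Bhamidi, Bresler and Sly, 2011). Different parameters can produce the same graph limit, so the limiting likelihood can be flat (Chatterjee and Diaconis, 2013). Finally, the sufficient statistics have non-Gaussian limits at phase transitions (Mukherjee and Xu, 2023; Liu, Shao, Shi and Xu, 2026; Miao and Zhao, 2026).

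Mele and Zhu (2023) address the first obstacle with a mean-field approximation. Using Chatterjee and Dembo (2016), they bound its error in the unscaled log-likelihood by $O(n^{9/5}(\log n)^{1/5})$ for $n$ nodes. The general bounds of Eldan (2018) and Augeri (2021) are also of larger order than $n$ here, whereas inference depends on likelihood differences of order one. Mele and Zhu ask whether their estimator is consistent, whether the model is identified at all parameter values, and whether a better variational approximation exists.

The available results on inference concern special cases. Mukherjee and Xu (2023) estimate the two-star model without covariates. Deb (2025) proves a studentized central limit theorem for the pseudo-likelihood estimator of the edge coefficient, with the other coefficients known and under a variance positivity condition. Mukherjee, Sen and Wu (2026) show that joint pseudo-likelihood estimation of the edge-triangle model is consistent under strong repulsion and ill-conditioned under attraction. They list limit distributions and the three-parameter model as open problems. Choi (2025) gives optimization guarantees for a regularized mean-field estimator.

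Our strategy is to *pin* a random fraction $1/\log n$ of the dyads, that is, to condition on their observed values. The pinned dyads reveal the phase of the network and the role of each node in it. We show that they also move the conditional model away from criticality. This model then has a stable mean-field solution, which can be found by a local iteration started from the data. Its normalizing constant can be expanded around that solution.

Our main result is that this expansion is accurate enough for likelihood inference at every parameter value. In the model of Mele and Zhu, all coefficients are estimated jointly at rate $\sqrt n$ or better, even without covariates, and the usual normal and chi-squared critical values apply. Pinning costs no efficiency when the mean-field maximizer is well separated. We also give conditions under which the uncorrected mean-field estimator is consistent, and conditions under which it is not.

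Several ingredients have precedents. Random conditioning is used to reduce correlations by Montanari (2008), Raghavendra and Tan (2012), and Jain, Koehler and Risteski (2019). Arora, Karger and Karpinski (1999) recover local fields from a random sample, and estimation conditional on part of the data goes back to the coding method of Besag (1974). Our corrections are in the tradition of Thouless, Anderson and Palmer (1977) and of linear response (Kappen and Rodríguez, 1998). For homogeneous ERGMs, the second-order role of two-stars and triangles appears in Ding and Fang (2024) and Fang, Liu, Su and Wang (2025), and Winstein (2025) proves central limit theorems within a phase. What is new here is the stability of the pinned model at all parameter values, the accuracy of its expansion under arbitrary covariates, and the inference that follows.

Section 2 defines the model and the estimator. Section 3 states the results and Section 4 discusses what remains open. The proofs are collected in the Appendix.

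## 2. The model and the variational method

### 2.1. Exponential random graph models

Let $\mathcal E$ be the set of dyads on $n$ nodes, so that a network is a point $x\in\{0,1\}^{\mathcal E}$. For $S\subset\mathcal E$, let $v(S)$ be the number of nodes covered by $S$, and write $x^S=\prod_{e\in S}x_e$ and $\partial_S=\prod_{e\in S}\partial/\partial x_e$. All polynomials in $x$ are multilinear.

A polynomial $Q$ is *admissible* if its degree is at most $k$ and
$$|\partial_SQ(0)|\le C_0\,n^{2-v(S)}\qquad(S\ne\emptyset).$$
This covers all subgraph counts with the usual dense scaling. Each copy of a subgraph may carry its own bounded weight, determined by covariates.

Let $T=(T_1,\dots,T_q)$ have admissible components and put $f_\theta=\theta\cdot T$. We observe one network $X$ from
$$\mathbb P_{\theta_0}(x)\propto\exp f_{\theta_0}(x),\qquad\|\theta_0\|\le C_0 .$$
The probability of link $e$ given all other dyads is $p_{\theta,e}(x)=\sigma(\partial_ef_\theta(x))$, where $\sigma(t)=1/(1+e^{-t})$.

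The numbers $k,q,C_0$ are fixed, while $T$ and $\theta_0$ may change arbitrarily with $n$. All our limit statements are therefore uniform in the parameter and the covariates.

For identification we use the matrix
$$\Gamma(\nu)=\frac1{n^2}\sum_{e}\partial_eT(\nu)\,\partial_eT(\nu)^\top+\frac1n\sum_{S:\,v(S)=3}\partial_ST(\nu)\,\partial_ST(\nu)^\top .$$

**Assumption 2.1.** For some fixed $c_0>0$, we have $\Gamma(p_{\theta_0}(X))\succeq c_0\,\mathrm{Id}$ with probability tending to one.

**Example 2.1.** Let $z_e$ be bounded dyadic covariates, including a constant, such that the smallest eigenvalue of $n^{-2}\sum_ez_ez_e^\top$ is bounded away from zero. Take
$$f_\theta(x)=\sum_e(\alpha\cdot z_e)x_e+\frac\beta n\,\#\{\text{two-stars}\}+\frac\gamma n\,\#\{\text{triangles}\}.$$
Up to a linear change of parameters, this is the model of Mele and Zhu with direct payoffs linear in the covariates.

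Assumption 2.1 holds at every $\theta_0$. To see this, fix any $\nu\in[0,1]^{\mathcal E}$ and $u=(u_\alpha,u_\beta,u_\gamma)$. Then $\partial_S(u\cdot T)$ equals $u_\gamma/n$ for a triangle, $(u_\beta+u_\gamma\nu_{jl})/n$ for the two-star $\{ij,il\}$, and $u_\alpha\cdot z_e+O(|u_\beta|+|u_\gamma|)$ for a dyad $e$. These give in turn that $u_\gamma^2$, $u_\beta^2$ and $\|u_\alpha\|^2$ are $O(u^\top\Gamma(\nu)u)$.

### 2.2. Pinning

Put each dyad in a set $B$ with probability $\varepsilon=1/\log n$, independently across dyads and of $X$. Let $A=\mathcal E\setminus B$. The log-likelihood conditional on $(B,X_B)$ is
$$\ell_B(\theta)=\theta\cdot T(X)-\log Z_B(\theta),\qquad Z_B(\theta)=\sum_{x_A}\exp f_\theta(x_A,X_B).$$
In the pinned model we substitute $X_B$ into every polynomial and index vectors and matrices by $A$. The choice $B=\emptyset$ gives the original model.

### 2.3. A corrected variational approximation

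For a potential $f$, the mean-field objective on $[0,1]^A$ is
$$F(\nu)=f(\nu)+H(\nu),\qquad H(\nu)=-\sum_e\big[\nu_e\log\nu_e+(1-\nu_e)\log(1-\nu_e)\big].$$
Its critical points solve $\mu=\sigma(\nabla f(\mu))$. At a point $\mu$ we write
$$d_e=\mu_e(1-\mu_e),\quad D=\operatorname{diag}(d_e),\quad J=\nabla^2f(\mu),\quad R=(D^{-1}-J)^{-1},\quad f_S=\partial_Sf(\mu).$$
Note that $D^{-1}-J=-\nabla^2F(\mu)$. With $\mathcal T$ the set of triangles contained in $A$, define
$$\Phi(\mu)=-\tfrac12\log\det(\mathrm{Id}-DJ)+\tfrac12\sum_{S\in\mathcal T}f_S^2\,d^S .$$
Given a smooth branch $\mu_\theta$ of critical points for $f=f_\theta$, our substitute for $\log Z_B(\theta)$ is
$$\Psi(\theta)=F(\mu_\theta)+\Phi(\mu_\theta).\tag{2.1}$$

Its derivatives are explicit. Since $(\mathrm{Id}-DJ)^{-1}=RD^{-1}=\mathrm{Id}+RJ$ and $J_{ee}=0$,
$$\partial_e\Phi=\frac{1-2\mu_e}2\Big[(JRJ)_{ee}+\sum_{e\in S\in\mathcal T}f_S^2d^{S\setminus e}\Big]+\frac12\operatorname{tr}(R\,\partial_eJ)+\sum_{e\notin S\in\mathcal T}f_{S\cup e}f_Sd^S.\tag{2.2}$$
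For $Q=u\cdot T$, put $a=\nabla Q(\mu)$, $K=\nabla^2Q(\mu)$ and $Q_S=\partial_SQ(\mu)$, with $\mu=\mu_\theta$. The derivative of $\mu_\theta$ in direction $u$ is $Ra$. Hence
$$u\cdot\nabla\Psi(\theta)=Q(\mu)+a^\top R\nabla\Phi+\tfrac12\operatorname{tr}(RK)+\sum_{S\in\mathcal T}Q_Sf_Sd^S.\tag{2.3}$$
We define the information matrix $\mathcal I(\theta)$ by
$$u^\top\mathcal I(\theta)u=a^\top Ra+\tfrac12\operatorname{tr}(RKRK)+\sum_{S\in\mathcal T}Q_S^2d^S.\tag{2.4}$$
The first term is the curvature of the mean-field likelihood. It can be of order $n^2$, but it can also vanish. The other two terms supply the information in that case.

**Algorithm 1.**

1. Draw $B$. Compute the pseudo-likelihood estimate $\tilde\theta$ by logistic regression of $X_e$ on $\partial_eT(X)$ over $e\in A$.
2. For $f=f_{\tilde\theta}$, start from the fitted probabilities $\nu=(p_{\tilde\theta,e}(X))_{e\in A}$ and let $\tilde R$ be the matrix $R$ at this point. Iterate $\nu\leftarrow\nu+\tilde R\,\nabla F(\nu)$ to obtain $\mu_{\tilde\theta}$.
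3. Using (2.2)–(2.4), return
$$\hat{\mathcal I}=\mathcal I(\tilde\theta),\qquad\hat\theta=\tilde\theta+\hat{\mathcal I}^{-1}\big(T(X)-\nabla\Psi(\tilde\theta)\big).$$

Under Assumption 2.1, with probability tending to one all steps are well defined and the iteration is a contraction with constant $o(1)$. Thus $O(\log n)$ iterations give any prescribed polynomial accuracy, and the algorithm runs in polynomial time. It involves neither simulation of networks nor global optimization.

## 3. Theoretical results

### 3.1. Accuracy of the approximation

**Theorem 3.1.** *There is a constant $C=C(k,q,C_0)$ such that the following holds with probability tending to one. The pinned mean-field equations have a smooth branch of solutions $\mu_\theta$ on the ball $\|\theta-\theta_0\|\le n^{-1/3}$, along which $D^{-1}-J\succeq(\varepsilon/4)\,\mathrm{Id}$. Step 2 of Algorithm 1, run at any $\theta$ in this ball, converges to $\mu_\theta$. Throughout the ball,*
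$$\|\nabla\log Z_B(\theta)-\nabla\Psi(\theta)\|\le(\log n)^C .$$
*In particular, replacing $\log Z_B$ by $\Psi$ changes $\ell_B(\theta)-\ell_B(\theta_0)$ by at most $n^{-1/3}(\log n)^C$.*

The theorem does not use Assumption 2.1. It also places no condition on the maximizers of the original mean-field problem, which may be degenerate or exponentially numerous.

### 3.2. Inference at every parameter value

**Theorem 3.2.** *Under Assumption 2.1 the following hold.*

*(a) For some $c>0$, we have $\hat{\mathcal I}\succeq cn\,\mathrm{Id}$ with probability tending to one. Moreover, $\hat\theta-\theta_0=O_P(n^{-1/2})$.*

*(b) For every deterministic sequence of nonzero vectors $u$,*
$$\frac{u\cdot(\hat\theta-\theta_0)}{(u^\top\hat{\mathcal I}^{-1}u)^{1/2}}\Rightarrow N(0,1),\qquad(\hat\theta-\theta_0)^\top\hat{\mathcal I}\,(\hat\theta-\theta_0)\Rightarrow\chi^2_q .$$

*(c) With probability tending to one the exact conditional log-likelihood $\ell_B$ has a maximizer $\hat\theta^{B}$, and $\hat{\mathcal I}^{1/2}(\hat\theta-\hat\theta^{B})\to0$ in probability.*

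The researcher does not need to know the phase of the model or which directions are weakly identified. The matrix $\hat{\mathcal I}$ adjusts to both.

### 3.3. Efficiency

Call $\theta_0$ *$c_1$-regular* if the unpinned mean-field objective satisfies, for some $\mu^*$,
$$F(\nu)\le F(\mu^*)-c_1\|\nu-\mu^*\|^2\qquad\text{for all }\nu\in[0,1]^{\mathcal E}.\tag{3.1}$$
In this case let $\Psi_*$ denote (2.1) for $B=\emptyset$ and the branch through $\mu^*$. Let $\mathcal I_*$ be the corresponding matrix (2.4) at $\theta_0$.

**Theorem 3.3.** *Suppose that Assumption 2.1 holds and that $\theta_0$ is $c_1$-regular for a fixed $c_1>0$. Then the maximum likelihood estimator $\hat\theta^{ML}$ exists with probability tending to one, and*
$$\mathcal I_*^{1/2}(\hat\theta^{ML}-\theta_0)\Rightarrow N(0,\mathrm{Id}).$$
*Moreover, $\mathcal I_*^{1/2}(\hat\theta-\hat\theta^{ML})\to0$ and $\mathcal I_*^{-1/2}\hat{\mathcal I}\,\mathcal I_*^{-1/2}\to\mathrm{Id}$ in probability.*

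The proof also gives local asymptotic normality of the full likelihood with information $\mathcal I_*$.

By strong concavity, (3.1) holds for arbitrary covariates when $\nabla^2f_{\theta_0}\preceq(4-2c_1)\mathrm{Id}$ on the cube. With finitely many node types it is also typical under attractive externalities of any strength.

**Proposition 3.1.** *Suppose that $\partial_Sf(0)\ge0$ whenever $|S|\ge2$, and that $f$ is invariant under a group of node permutations with $m$ orbits on $\mathcal E$. For every $n$, the potential $f+\alpha\sum_ex_e$ satisfies (3.1) for all $\alpha\in\mathbb R$ outside a set of Lebesgue measure at most $Cmc_1$, where $C$ is an absolute constant.*

### 3.4. The uncorrected mean-field estimator

The mean-field estimator $\hat\theta^{MF}$ maximizes $\ell^{MF}(\theta)=\theta\cdot T(X)-\max_\nu\{f_\theta(\nu)+H(\nu)\}$, without pinning. Here $f_\theta(\nu)$ is the exact expected potential under independent links. The formula printed by Mele and Zhu differs from it by diagonal terms of total size $O(n)$.

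**Proposition 3.2.** *Assume the hypotheses of Theorem 3.3.*

*(a) If $\mathcal I_*\succeq cn^2\mathrm{Id}$ for a fixed $c>0$, then $\hat\theta^{MF}$ is consistent at rate $n$, and*
$$\hat\theta^{MF}=\hat\theta^{ML}+\mathcal I_*^{-1}b+o_P(1/n),\qquad b=\nabla\Psi_*(\theta_0)-T(\mu^*)=O(n).$$
*In Example 2.1 with fixed $\beta>0$, $\gamma\ge0$ and $\max_e\mu_e^*\le1/2$, the standardized bias $\|\mathcal I_*^{-1/2}b\|$ is bounded away from zero.*

*(b) Suppose that $T$ is invariant under a group of node permutations with fewer than $q$ orbits on $\mathcal E$. There is a fixed $r_0>0$ such that, for every network, if $\ell^{MF}$ has a maximizer at distance less than $r_0$ from $\theta_0$, then it also has one at distance exactly $r_0$.*

In case (b) the set of maximizers cannot shrink to $\theta_0$. The main Monte Carlo design of Mele and Zhu has three kinds of dyads and four parameters, so it falls under (b) at every regular parameter value. Theorem 3.2 shows that all four parameters can nevertheless be estimated.

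## 4. Conclusions and future work

After pinning and correction, the mean-field method gives uniformly valid inference for dense ERGMs, and it matches maximum likelihood at regular parameter values.

Three questions remain. At irregular parameter values we match the conditional likelihood only, and the pinned dyads may carry further information. Our parameters are bounded, so sparse networks are not covered. Finally, the results are asymptotic and the logarithmic factors have not been optimized. We report no simulations, and the choice of $\varepsilon$ in small networks needs numerical study.

## Appendix

We first expand the likelihood of any model that is localized near a stable mean-field solution (A.1–A.3). We then show that pinning produces such a model (A.4) and derive the statistical results (A.5–A.8).

### A.1. Conventions and tools

Put $L=\log n$. Constants depend only on the fixed constants of the statement being proved, and $\tilde O(t)$ means $O(L^Ct)$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(e^{-cL^2})$. We may intersect polynomially many such events. By Markov's inequality, w.o.p. such an event also has overwhelming conditional probability given any $\sigma$-field.

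The symbol $\|\cdot\|$ denotes the Euclidean or operator norm. Row and column sums are always sums of absolute values. The squared operator norm is at most the largest row sum times the largest column sum.

From now on admissible polynomials may have degree up to $2k$ and any fixed constant in place of $C_0$. A set of dyads has $O(n^j)$ supersets of bounded size with $j$ additional nodes. Hence an admissible $f$ satisfies
$$\sum_{U\supseteq S}\ \sup_{\nu}|\partial_Uf(\nu)|=O(n^{2-v(S)})\qquad(S\neq\emptyset),\tag{A.1}$$
with the supremum over the unit cube. In particular, pinning preserves admissibility, and $p_e=\sigma(\partial_ef)$ lies in $[c,1-c]$.

The Hessian of $f$ has zero diagonal and entries $O(\omega_{eg})$, where $\omega_{eg}=1/n$ if $e\ne g$ share a node and $\omega_{eg}=1/n^2$ if they are disjoint. We have $\sum_g\omega_{eg}=O(1)$ and $\sum_g\omega_{eg}^2=O(1/n)$. A *star* is the set of all dyads containing a given node. For a star $W$,
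$$\sum_{e\in W}\omega_{eg}=O(1/n)\qquad(g\notin W).\tag{A.2}$$

For a polynomial $P$ of bounded degree, let $\iota_g(P)=\sum_{U\ni g}|\partial_UP(0)|$. Call $P$ *spread* if $\sum_g\iota_g=O(1)$ and $\max_g\iota_g=O(1/n)$. These bounds persist if the values at $0$ are replaced by suprema over the cube. By (A.1), each $\partial_ef$ is spread.

Let $X$ have law proportional to $e^f$, and put $\xi=X-p(X)$. Writing $\Delta_eG=G|_{x_e=1}-G|_{x_e=0}$, we have for every function $G$
$$\mathbb E[\xi_eG]=\mathbb E[p_e(1-p_e)\Delta_eG].\tag{A.3}$$

**Lemma A.1.** *If $f$ is admissible and $P$ is spread, then $P(X)-P(p(X))=O(L/\sqrt n)$ w.o.p.*

*Proof.* We use the method of Chatterjee (2007). Write
$$P(x)-P(p)=\sum_g\xi_g\int_0^1\partial_gP(p+s\xi)\,ds.$$
Let $c_g(x)$ be the integral computed with $x_g$ set to zero, and let $Y=\sum_gc_g\xi_g$. The function $\partial_gP$ ignores coordinate $g$, and changing $x_g$ moves the other coordinates of $p+s\xi$ by $O(1/n)$. Since $\sum_{g,e}\sup|\partial_g\partial_eP|=O(1)$, we get $Y=P(x)-P(p(x))+O(1/n)$ for every $x$. It follows that $\Delta_gY=O(1/n)$.

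Also $\sum_g|c_g|=O(1)$. So (A.3) gives $|\mathbb E\,Ye^{\lambda Y}|\le C|\lambda|n^{-1}\mathbb Ee^{\lambda Y}$ for $|\lambda|\le n$, and hence $\mathbb Ee^{\lambda Y}\le e^{C\lambda^2/n}$. Apply Markov's inequality with $\lambda=\pm cL\sqrt n$. ∎

We need two inequalities for symmetric $N\times N$ matrices (Tropp, 2012, Corollary 7.5 and Theorem 1.4).

- *Bounded differences.* Suppose that $M$ is a function of independent variables, and that the square of any change in $M$ caused by the $g$-th variable is $\preceq V_g$, with $V_g$ deterministic. Then $\mathbb P(\|M-\mathbb EM\|\ge t)\le2N\exp(-t^2/(8\|\sum_gV_g\|))$.
- *Bernstein.* If the $M_g$ are independent and centered with $\|M_g\|\le\rho$, then $\mathbb P(\|\sum M_g\|\ge t)\le2N\exp(-t^2/(2\|\sum\mathbb EM_g^2\|+2\rho t/3))$.

**Lemma A.2.** *Fix a network $x$. Let $B$ contain each dyad independently with probability $\varepsilon\in(0,1)$, and put $\hat x_e=x_e1_{\{e\in B\}}/\varepsilon$. For a polynomial $P$ of degree at most $j$,*
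$$\mathbb P(|P(\hat x)-P(x)|>t)\le2\exp\Big(-2\varepsilon^{2j}t^2\Big/\sum_g\iota_g(P)^2\Big).$$
*For admissible $f$ of degree at most $j$, w.o.p.*
$$\|\nabla f(\hat x)-\nabla f(x)\|_\infty+\|\nabla^2f(\hat x)-\nabla^2f(x)\|=O(\varepsilon^{-j}L/\sqrt n).$$

*Proof.* Multilinearity gives $\mathbb EP(\hat x)=P(x)$. The first claim is then McDiarmid's inequality, and it implies the gradient bound.

Changing the membership of $g$ changes $\nabla^2f(\hat x)$ by a matrix dominated entrywise by $\varepsilon^{-j}N_g$. Here $N_g(e,e')=\sum_{U\supseteq\{e,e',g\}}|\partial_Uf(0)|$ for distinct $e,e',g$, and $N_g(e,e')=0$ otherwise. By diagonal dominance we may take $V_g$ to be $\varepsilon^{-2j}$ times the diagonal matrix of row sums of $N_g^2$. By (A.1),
$$\sum_{g,e'}N_g(e,e')\sum_{e''}N_g(e',e'')=O(1)\cdot O(1/n).$$
The matrix bounded differences inequality finishes the proof. ∎

Call a matrix *diffuse* if its entries are $\tilde O(1/n)$ and its row and column sums are $\tilde O(1)$. Hessians of admissible polynomials are diffuse. The class is closed under products and under multiplication by diagonal matrices with entries $\tilde O(1)$.

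**Lemma A.3.** *Suppose that $f$ is admissible, $\mu\in[c,1-c]^A$, and $D^{-1}-J\succeq\kappa\,\mathrm{Id}$ with $1/\kappa=\tilde O(1)$. Then $R-D$ is diffuse. The same holds when $D$ and $J$ are first restricted to any subset of $A$. If $\kappa$ is a constant, no logarithms occur.*

*Proof.* The hypothesis passes to principal submatrices. Let $w=Rb$ with $\|b\|_\infty\le1$, so that $\|w\|\le n/\kappa$. For the part $W$ of a star that lies in the index set,
$$(D^{-1}-J)_{WW}\,w_W=b_W+J_{W,W^c}\,w_{W^c}.$$
By (A.2), $\|J_{W,W^c}\|=O(n^{-1/2})$. Hence $\|w_W\|=\tilde O(\sqrt n)$ for every star. Cauchy–Schwarz now gives $\sum_g\omega_{eg}|w_g|=\tilde O(1)$, so $w=D(b+Jw)$ has entries $\tilde O(1)$. Thus the symmetric matrix $R$ has row and column sums $\tilde O(1)$. Finally, $R-D=DJR$. ∎

### A.2. Moments in a localized model

A *perturbation* of $f_0$ is a potential $f_0+tQ$ with $Q$ admissible and $|t|\le n^{-1/3}$. An admissible $f_0$ in the variables $x_A$ is *localized* at $\bar\mu\in[c,1-c]^A$ if the following hold, for a constant $\eta\in(0,1/20)$.

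- **(L1)** At $(f_0,\bar\mu)$ we have $D^{-1}-J\succeq\kappa\,\mathrm{Id}$, with $1/\kappa=\tilde O(1)$.
- **(L2)** In the model of each perturbation of $f_0$, $\|p(X)-\bar\mu\|_\infty\le n^{-\eta}$ w.o.p.

In this subsection $f_0$ is localized, $f$ is a perturbation of it, and $X$ has law proportional to $e^f$.

**Lemma A.4.** *On the box $\|\nu-\bar\mu\|_\infty\le n^{-\eta/2}$ we have $D^{-1}-J\succeq(\kappa/2)\mathrm{Id}$, and $F$ has a unique critical point $\mu$ there. This point depends smoothly on $f$, and $\|p(X)-\mu\|_\infty=\tilde O(n^{-1/2})$ w.o.p. The iteration of Algorithm 1 converges to $\mu$ from every starting point within $2n^{-\eta}$ of $\bar\mu$ in $\|\cdot\|_\infty$.*

*Proof.* On the box, $D^{-1}-J$ differs from its value at $(f_0,\bar\mu)$ by a matrix with row sums $O(n^{-\eta/2})$. This gives the lower bound and uniqueness. By Lemma A.3, if $\tilde R$ is computed at any point of the box, then $\nu\mapsto\nu+\tilde R\nabla F(\nu)$ has Lipschitz constant $o(1)$ in $\|\cdot\|_\infty$ on the box.

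By Lemma A.1, w.o.p. $\nabla F(p(X))=\nabla f(p(X))-\nabla f(X)$ has entries $\tilde O(n^{-1/2})$. Together with (L2), this shows that the map preserves a ball of radius $\tilde O(n^{-1/2})$ around $p(X)$ inside the box. It therefore has a fixed point $\mu$ in that ball. The remaining claims follow from the contraction property and the implicit function theorem. ∎

All quantities below are evaluated at $\mu$. Put $y=X-\mu$ and $m_S=\mathbb E\,y^S$.

**Lemma A.5.** *Each of the following holds up to an error $\tilde O(n^{-2})$, uniformly over sets $S$ of bounded size.*

*(a) $m_S=f_Sd^S$ for $|S|\ge3$. In particular, $m_S=\tilde O(n^{-2})$ for such $S$ unless $S$ is a triangle.*

*(b) $m_{\{e,g\}}=R_{eg}$ for $e\ne g$.*

*(c) For admissible $Q$ with $K=\nabla^2Q(\mu)$,*
$$\mathbb E\big(\partial_eQ(X)-\partial_eQ(\mu)\big)^2=(KRK)_{ee}+\sum_{e\in S\in\mathcal T}Q_S^2d^{S\setminus e}.$$

*(d) $m_{\{e\}}=(R\nabla\Phi)_e$.*

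*Proof.* Let
$$r_e=\partial_ef(X)-\partial_ef(\mu)=\sum_{U\ne\emptyset,\ e\notin U}f_{U\cup e}\,y^U.$$
We call $|f_{U\cup e}|$ the *weight* of $U$. The total weight is $O(1)$, and the sets containing any given dyad have total weight $O(1/n)$. The variable $r_e$ is bounded, and by Lemma A.4 it is $\tilde O(n^{-1/2})$ w.o.p.

For $e\notin S$ we have $m_{S\cup e}=\mathbb E[(p_e-\mu_e)y^S]$. Taylor expansion of $\sigma$ gives, with bounded constants $c_e$,
$$d_e^{-1}m_{S\cup e}=\mathbb E\Big[\Big(r_e+\tfrac{1-2\mu_e}2r_e^2+c_er_e^3\Big)y^S\Big]+\tilde O(n^{-2}).\tag{A.4}$$

*Step 1: rough bounds.* Given $X_{A\setminus S}$, the law of $X_S$ has density proportional to $\exp\sum_{\emptyset\ne U\subseteq S}b_Uy^U$ with respect to independent Bernoulli$(\mu_e)$ links. The coefficients satisfy:

- $b_{\{e\}}=r_e+O(1/n)=\tilde O(n^{-1/2})$ w.o.p.;
- $b_U=O(1/n)$ for $|U|\in\{2,3\}$;
- $b_U=O(n^{-2})$ for $|U|\ge4$.

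Expand the exponential to third order, with remainder $\tilde O(n^{-2})$. A product of terms contributes to the mean of $y^S$ only if its sets $U$ cover $S$. Therefore $m_S=\tilde O(1/n)$ for $|S|\ge2$, and $m_S=\tilde O(n^{-2})$ for $|S|\ge5$. This proves (a) for $|S|\ge5$.

Taking $S=\emptyset$ in (A.4) shows that $(D^{-1}-J)\mathbb Ey$ has entries $\tilde O(1/n)$. By Lemma A.3, so does $\mathbb Ey$.

The identity $y_e^2=d_e+(1-2\mu_e)y_e$ reduces any product of boundedly many coordinates of $y$ to a multilinear polynomial in $y$. Its constant term is zero if some dyad occurs exactly once in the product. The rough bounds give
$$\mathbb E[\text{product}]=\text{constant term}+\tilde O(1/n).\tag{A.5}$$

*Step 2: the nonlinear terms.* Let $S\ne\emptyset$, and suppose that (a) is known for sets of size at least $|S|+2$. We claim that $\mathbb E[r_e^2y^S]=\tilde O(n^{-2})$.

Expand $r_e^2$ over pairs $(U,U')$. The pairs for which $U,U',S$ are disjoint and their union is not a triangle contribute $\tilde O(n^{-2})$ by (a). The other pairs have total weight $O(1/n)$, so by (A.5) only their constant terms matter. A nonzero constant term requires $U\triangle U'\subseteq S\subseteq U\cup U'$. Then one of $U,U'$ meets $S$, and it determines the other up to $O(1)$ choices. Such pairs have total weight $O(n^{-2})$, which proves the claim.

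The same bound holds for $\mathbb E[r_e^3y^S]$. To see this, expand one factor $r_e$. If $U$ is disjoint from $S$, apply the claim to $S\cup U$. The sets meeting $S$ have weight $O(1/n)$, and $\mathbb Er_e^2=\tilde O(1/n)$. Once (a) is fully proved, this argument also gives $\mathbb Er_e^3=\tilde O(n^{-2})$.

*Step 3: a linear system.* Under the hypothesis of Step 2, expand $\mathbb E[r_ey^S]$ for $e\notin S$. By (A.5), the sets $U$ meeting $S$ contribute $f_{S\cup e}d^S+\tilde O(n^{-2})$.

The sets disjoint from $S$ with $|U|\ge2$ contribute $\tilde O(n^{-2})$. This is clear from (a) unless $U\cup S$ is a triangle. There are at most $n$ sets $U$ of that kind, each has $v(U\cup e)\ge4$, and each has $m_{U\cup S}=\tilde O(1/n)$.

Only singletons outside $S$ remain, so (A.4) becomes
$$\sum_{g\notin S}(D^{-1}-J)_{eg}\,m_{S\cup g}=f_{S\cup e}\,d^S+\tilde O(n^{-2})\qquad(e\notin S).\tag{A.6}$$
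If $|S|\ge2$, the right side is $\tilde O(n^{-2})$ except for at most one $e$, where it is $O(1/n)$. Lemma A.3 on $A\setminus S$ then gives $m_{S\cup e}=d_ef_{S\cup e}d^S+\tilde O(n^{-2})$. Applying this first with $|S|=3$ and then with $|S|=2$ proves (a).

For $S=\{g\}$, put $w_e=m_{\{e,g\}}$ for $e\ne g$ and $w_g=d_g$. By (A.6) and Step 1, $(D^{-1}-J)w$ equals $1+\tilde O(1/n)$ at $g$ and $\tilde O(n^{-2})$ elsewhere. Lemma A.3 gives (b).

*Step 4: the remaining claims.* For (c), expand the square over pairs $(U,U')$, with weights defined from $Q$. By (A.5), the overlapping pairs contribute $\sum_UQ_{U\cup e}^2d^U+\tilde O(n^{-2})$. In this sum the terms with $v(U\cup e)\ge4$ total $O(n^{-2})$. Disjoint singletons contribute $\sum_{g\ne g'}K_{eg}K_{eg'}R_{gg'}+\tilde O(n^{-2})$. The other disjoint pairs contribute $\tilde O(n^{-2})$, because those whose union is a triangle have weight $O(1/n)$. Since $R_{gg}=d_g+\tilde O(1/n)$ and $\sum_gK_{eg}^2=O(1/n)$, we obtain (c).

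Finally, take $S=\emptyset$ in (A.4):
$$\big((D^{-1}-J)\mathbb Ey\big)_e=\sum_{|U|\ge2,\ e\notin U}f_{U\cup e}\,m_U+\tfrac{1-2\mu_e}2\mathbb Er_e^2+\tilde O(n^{-2}).$$
By (a)–(c), the right side equals (2.2) up to $\tilde O(n^{-2})$. Lemma A.3 gives (d). ∎

### A.3. Expansion of the likelihood

Let $f_0$ be localized, with critical point $\mu_0$. Let $T$ be any vector of admissible polynomials of bounded length. Write $Z(h)$, $\Psi(h)$ and $\mathcal I(h)$ for the normalizing constant, (2.1) and (2.4) at the potential $f_0+h\cdot T$. Put
$$\|h\|_*^2=\|\nabla(h\cdot T)(\mu_0)\|^2+n\|h\|^2 .$$
Since $c\,\mathrm{Id}\preceq R\preceq\tilde O(1)\mathrm{Id}$, formula (2.4) gives, for $Q=u\cdot T$,
$$c\sum_{S\subseteq A,\ v(S)\in\{2,3\}}Q_S^2\ \le\ u^\top\mathcal I(0)u\ =\ \tilde O(\|u\|_*^2).\tag{A.7}$$

**Lemma A.6.** *(a) For $\|h\|\le n^{-1/3}$, $\nabla\log Z(h)-\nabla\Psi(h)=\tilde O(1)$.*

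*(b) Uniformly over $\|h\|_*\le n^{1/20}$ and all $u$,*
$$u^\top(\mathcal I(h)-\mathcal I(0))u=\tilde O(n^{-9/20})\|u\|_*^2,$$
$$u\cdot\big(\nabla\Psi(h)-\nabla\Psi(0)-\mathcal I(0)h\big)=\tilde O(n^{-2/5})\|u\|_*,$$
$$\log Z(h)-\log Z(0)=h\cdot\nabla\Psi(0)+\tfrac12h^\top\mathcal I(0)h+o(1).$$

*(c) Under $f_0$, every admissible $Q$ satisfies $Q(X)-\mathbb EQ(X)=\tilde O(\|\nabla Q(\mu_0)\|+\sqrt n)$ w.o.p.*

*Proof.* (a) Let $\|u\|=1$ and $Q=u\cdot T$. Then
$$u\cdot\nabla\log Z=\mathbb EQ(X)=Q(\mu)+\sum_{S\ne\emptyset}Q_Sm_S,\qquad\sum_{S\ne\emptyset}|Q_S|=O(n^2).$$
Substituting Lemma A.5 gives (2.3) with error $\tilde O(1)$.

(b) Let $u'=h/\|h\|$ and $Q'=u'\cdot T$, with gradient $a'$ and Hessian $K'$. Follow the path $f_0+tQ'$ for $0\le t\le\|h\|\le n^{-9/20}$, and denote $t$-derivatives by dots.

The vector $\dot\mu=Ra'$ has entries $\tilde O(1)$ and norm $\tilde O(\|a'\|)$. Hence $\dot f_S$ and $\dot Q_S$ are $\tilde O(n^{2-v(S)})$, and $\|\dot a\|=\|K\dot\mu\|=\tilde O(\|a'\|)$. The matrix $\dot R=R(\dot J+D^{-2}\dot D)R$ is a diagonal matrix with entries $\tilde O(1)$ plus a diffuse matrix. Formula (2.2) now shows that $R\nabla\Phi$ and its $t$-derivative have entries $\tilde O(1/n)$, and so have norm $\tilde O(1)$.

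Differentiate (2.3) along the path. The first term gives $a^\top Ra'$, and the second gives $\tilde O(\|a\|+\|a'\|)$. With $\mu$ held fixed, the last two give $\frac12\operatorname{tr}(RK'RK)+\sum_{\mathcal T}Q_SQ'_Sd^S$. Their partial derivatives in $\mu_e$ are $\tilde O(1/n)$. For the triangle sum this follows from (A.1). For the trace, use
$$\partial_e\operatorname{tr}(RK)=\operatorname{tr}\big((R-D)\,\partial_eK\big)+\operatorname{tr}\big(RKR\;\partial_e(J-D^{-1})\big).$$
In each product the first factor is diffuse, and the absolute entries of the second sum to $O(1)$. Since $\|\dot\mu\|_1=\tilde O(n\|a'\|)$, we conclude that
$$\frac d{dt}\,u\cdot\nabla\Psi=u^\top\mathcal I\,u'+\tilde O(\|a\|+\|a'\|).\tag{A.8}$$
Differentiating (2.4) in the same way gives
$$\frac d{dt}\,u^\top\mathcal I\,u=\tilde O(\|a\|\,\|a'\|+\|a\|^2+n).$$

By Gronwall's inequality, $\|a'\|\le2\|u'\|_*$ along the path. So $a$ moves by $\tilde O(\|h\|_*)$, and $\|a\|\le2\|u\|_*$. Integrating the last display and using $\|u\|_*\ge\sqrt n$ gives the first estimate. The second follows from the first by polarization and integration of (A.8). The third follows from the second and (a) by one more integration.

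(c) Apply (b) with $T=Q$ and $h=\pm L^{-C}(\|\nabla Q(\mu_0)\|+\sqrt n)^{-1}$. For $C$ large, (a) and (A.7) give $\mathbb E\exp(h(Q-\mathbb EQ))=O(1)$. Now use Markov's inequality. ∎

### A.4. Proof of Theorem 3.1

Let $f=f_{\theta_0}$, $\mathcal G=\sigma(B,X_B)$ and $\bar\mu=\mathbb E[X_A\mid\mathcal G]=\mathbb E[p(X)_A\mid\mathcal G]$. Since $B$ is independent of $X$, the conditional law of $X_A$ given $\mathcal G$ is the pinned model. By Lemmas A.4 and A.6(a), it suffices to show that w.o.p. this model is localized at $\bar\mu$ with $\kappa=\varepsilon/2$.

By Lemma A.2, w.o.p. $p(X)$ is within $\tilde O(n^{-1/2})$ of the $\mathcal G$-measurable vector $\sigma(\nabla f(\hat X))$. Taking conditional expectations, w.o.p.
$$\|\sigma(\nabla f(\hat X))_A-\bar\mu\|_\infty+\|p(X)_A-\bar\mu\|_\infty=\tilde O(n^{-1/2}).\tag{A.9}$$

*Step 1: a typical network is at least marginally stable.* Generate $B$ in two rounds. First draw $B'$ with inclusion probability $\varepsilon/2$. Then add each dyad of $A'=\mathcal E\setminus B'$ with probability $\varepsilon'=\varepsilon/(2-\varepsilon)$. Define
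$$D[x]=\operatorname{diag}\big(\sigma'(\partial_ef(x))\big),\qquad M[x]=D[x]^{1/2}\,\nabla^2f(x)\,D[x]^{1/2}.$$
Let $\hat D$ and $\hat M$ be these matrices at the reweighted sample built from $B'$. By Lemma A.2, w.o.p. they are within $\tilde O(n^{-1/2})$ of $D[X]$ and $M[X]$ in operator norm. Condition on a value of $(B',X_{B'})$ for which this event has overwhelming conditional probability.

Let $w$ be a top unit eigenvector of the principal submatrix $\hat M_{A'}$, and put $w'=\hat D^{-1/2}w$. Under the conditioning these vectors are deterministic. We have $\Delta_ep_g=D[X]_{gg}\,\partial_e\partial_gf(X)+O(\omega_{eg}^2)$. So (A.3) gives, with matrices restricted to $A'$,
$$0\le\mathbb E(w'\cdot\xi_{A'})^2=\mathbb E\,w'^\top D[X]^{1/2}(\mathrm{Id}-M[X])D[X]^{1/2}w'+O(1/n)=1-\lambda_{\max}(\hat M_{A'})+\tilde O(n^{-1/2}).$$
Hence $\lambda_{\max}(M[X]_{A'})\le1+\tilde O(n^{-1/2})$ w.o.p.

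*Step 2: the second round creates a gap.* Condition on $X$ and $B'$. Let $M_+$ be the positive part of $M[X]_{A'}$, and let $s_e$ be the columns of $M_+^{1/2}$. Then
$$\|s_e\|^2=(M_+)_{ee}\le\big((M[X]_{A'})^2\big)_{ee}^{1/2}=O(n^{-1/2}),$$
$$\lambda_{\max}(M[X]_A)\le\|(M_+)_A\|=\Big\|\sum_{e\in A'}1_{\{e\in A\}}s_es_e^\top\Big\|.$$
The last sum has mean $(1-\varepsilon')M_+$. By the matrix Bernstein inequality, w.o.p. it is within $Ln^{-1/4}$ of its mean. Thus $\lambda_{\max}(M[X]_A)\le1-\varepsilon/3$ w.o.p. Since $D[X]^{-1}\succeq4\,\mathrm{Id}$, this gives
$$(D[X]^{-1}-\nabla^2f(X))_A\succeq\varepsilon\,\mathrm{Id}\quad\text{w.o.p.}$$

Now take conditional expectations given $\mathcal G$. For nonempty $U\subseteq A$, replacing one $X_e$ by $p_e(X)$ and using (A.9) gives $\mathbb E[(X_A-\bar\mu)^U\mid\mathcal G]=\tilde O(n^{-1/2})$. Expanding around $\bar\mu$ and using (A.1), we find
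$$\mathbb E[\partial_e\partial_gf(X)\mid\mathcal G]=\partial_e\partial_gf(\bar\mu,X_B)+\tilde O(n^{-1/2})\,\omega_{eg}.$$
The diagonal part is controlled by (A.9). This proves (L1) with $\kappa=\varepsilon/2$.

*Step 3: perturbations do not change the phase.* Fix a dyad $e$. Write $x=(s,z)$, where $s$ lists the dyads sharing a node with $e$, including $e$, and $z$ lists the others. For each of the at most $4^n$ values of $s$, consider the two polynomials
$$z\mapsto n^{-1}[f(s,z)-f(0,z)],\qquad z\mapsto\partial_ef(s,z).$$
By (A.1) and (A.2), they have $\iota_g=O(n^{-2})$ for every $g$. Call $z$ *typical* if, for each of these polynomials, the values at $z$ and at $\hat z$ differ by at most $n^{-1/8}$. Let $\mathcal B_t$ be the event $|\partial_ef(X)-\partial_ef(\hat X)|>t$, and put $t_0=n^{-1/20}$.

By Lemma A.2, a union bound and Markov's inequality, w.o.p. the following hold for all $e$:
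$$\mathbb P(z\text{ is not typical}\mid\mathcal G)\le e^{-n^{1.7}},\qquad\mathbb P(\mathcal B_{t_0}\mid\mathcal G)\le e^{-n^{0.89}}.$$
Fix such a value of $(B,X_B)$. This also fixes $\hat X$. There is then a typical $z'$ with $\mathbb P(\mathcal B_{t_0}\mid\mathcal G,z')\le2e^{-n^{0.89}}$.

Consider any perturbation of the pinned model. Its density with respect to the pinned model is at most $e^{Cn^{5/3}}$, so $z$ is still typical w.o.p. Given a typical $z$, the perturbed log-weight of $s$ equals
$$f(s,z)-f(0,z)+O(n^{2/3})=f(s,z')-f(0,z')+O(n^{7/8}).$$
So the perturbed law of $s$ given $z$ has density at most $e^{Cn^{7/8}}$ with respect to the unperturbed law of $s$ given $z'$. Also $|\partial_ef(s,z)-\partial_ef(s,z')|\le2n^{-1/8}\le t_0$. The perturbed probability of $\mathcal B_{2t_0}$ given $z$ is therefore at most $2\exp(Cn^{7/8}-n^{0.89})$.

The perturbation changes $\partial_ef$ by $O(n^{-1/3})$. With (A.9) and a union bound over $e$, we obtain (L2) for $\eta=1/25$. ∎

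### A.5. Proof of Theorem 3.2

We use the notation of A.3 for the pinned model at $\theta_0$, and put $\mathcal I_0=\mathcal I(\theta_0)$.

*Step 1: the information.* By (A.1), the partial derivatives of $\Gamma$ are $O(n^{-2})$. The terms of $\Gamma$ whose index set meets $B$ total $O(|B|/n^2)$. Also $\|(\mu_0,X_B)-p_{\theta_0}(X)\|_1=o(n^2)$ w.o.p. So Assumption 2.1 holds, with $c_0/2$, at $(\mu_0,X_B)$ and with the sums restricted to $A$. By (A.7), with probability tending to one,
$$u^\top\mathcal I_0u\ \ge\ c\sum_{S\subseteq A,\ v(S)\in\{2,3\}}(u\cdot T)_S^2\ \ge\ c'\|u\|_*^2\ \ge\ c'n\|u\|^2\quad\text{for all }u.\tag{A.10}$$
This event is $\mathcal G$-measurable. From now on we condition on a value of $(B,X_B)$ for which (A.10) holds and the pinned model is localized. All estimates are uniform over such values.

*Step 2: the score.* Let $\zeta=\mathcal I_0^{-1/2}(T(X)-\nabla\Psi(\theta_0))$. Lemma A.6(b) with $h=\mathcal I_0^{-1/2}w$ gives, uniformly for bounded $w$,
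$$\mathbb Ee^{w\cdot\zeta}=e^{\|w\|^2/2+o(1)},\qquad\ell_B(\theta_0+h)-\ell_B(\theta_0)=w\cdot\zeta-\tfrac12\|w\|^2+o(1).$$
So $\zeta\Rightarrow N(0,\mathrm{Id})$. Since $\ell_B$ is concave, a maximizer exists with probability tending to one, and every maximizer satisfies $\mathcal I_0^{1/2}(\hat\theta^B-\theta_0)=\zeta+o_P(1)$.

*Step 3: the preliminary estimate.* Fix a unit vector $u$, and let $Q=u\cdot T$ and $G=\nabla Q(X)\in\mathbb R^A$. The derivative of the log pseudo-likelihood at $\theta_0$ in direction $u$ is $Y=\sum_{e\in A}G_e\xi_e$. By (A.3), $\mathbb EY^2=\sum_e\mathbb E[G_ep_e(1-p_e)\Delta_eY]$, where
$$\Delta_eY=G_e+\sum_{g\ne e}\big[\partial_e\partial_gQ(X)\,\xi_g+O(\omega_{eg}|G_g|+\omega_{eg}^2)\big].$$
A second use of (A.3) bounds the contribution of each term containing $\xi_g$ by $O(\omega_{eg}^2)$. By Lemma A.5(c),
$$\mathbb EY^2=O(\mathbb E\|G\|^2+n)=\tilde O(\|u\|_*^2).\tag{A.11}$$

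On bounded sets of parameters, the second derivative of the log pseudo-likelihood in direction $u$ is at most $-c\|G\|^2$. The rough bounds in Lemma A.5 give $\|\mathbb EG-a\|=\tilde O(1)$. By Lemma A.5(c),
$$\mathbb E\|G-a\|^2=\tau+\tilde O(1),\qquad\tau:=\operatorname{tr}(KRK)+\sum_{S\in\mathcal T}\sum_{e\in S}Q_S^2d^{S\setminus e}.\tag{A.12}$$
With (A.10), this gives $\mathbb E\|G\|^2\ge c\|u\|_*^2$.

We next show that $\|G\|^2$ concentrates. Let $P$ be the multilinear polynomial that equals $\|\nabla Q(x)\|^2$ on $\{0,1\}^A$. A dyad $e$ with $j$ nodes among those covered by $S$ contributes $O(n^{j-v(S)})$ to the coefficient of $x^S$, and there are $O(n^{2-j})$ such dyads. So $P$ is admissible.

Expanding in $y$, the coefficient $\partial_gP(\mu_0)$ equals $2(Ka)_g$ plus terms $O(|Q_{U\cup e}Q_{U'\cup e}|)$, where $U,U'$ are nonempty, do not contain $e$, and satisfy $U\triangle U'\subseteq\{g\}\subseteq U\cup U'$. One of the two sets contains $g$ and leaves $O(1)$ choices for the other. By (A.1) these terms total $O(1/n)$. Hence $\|\nabla P(\mu_0)\|=O(\|a\|+1)$, and Lemma A.6(c) gives w.o.p.
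$$\|G\|^2-\mathbb E\|G\|^2=\tilde O(\|u\|_*)=\tilde O(n^{-1/2})\|u\|_*^2.\tag{A.13}$$

The variable $Y$ is linear in $u$, and $\|G\|^2$ is quadratic in $u$. Apply (A.11) and (A.13), after rescaling, to a $\|\cdot\|_*$-orthonormal basis and its pairwise sums. With probability tending to one, we get $|Y|=\tilde O(\|u\|_*)$ and $\|G\|^2\ge c\|u\|_*^2$ for all $u$ simultaneously. By concavity of the log pseudo-likelihood, $\tilde\theta$ then exists and $\|\tilde\theta-\theta_0\|_*=\tilde O(1)$.

*Step 4: the update.* By Theorem 3.1 the algorithm finds $\mu_{\tilde\theta}$. By Lemma A.6(b) and (A.10),
$$\mathcal I_0^{-1/2}\hat{\mathcal I}\,\mathcal I_0^{-1/2}=\mathrm{Id}+\tilde O(n^{-9/20}),$$
$$\mathcal I_0^{-1/2}\big(T(X)-\nabla\Psi(\tilde\theta)\big)=\zeta-\mathcal I_0^{1/2}(\tilde\theta-\theta_0)+\tilde O(n^{-2/5}).$$
By (A.7), $\mathcal I_0^{1/2}(\tilde\theta-\theta_0)=\tilde O(1)$. Therefore
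$$\mathcal I_0^{1/2}(\hat\theta-\theta_0)=\zeta+o_P(1).\tag{A.14}$$
The matrix $\mathcal I_0$ is deterministic under the conditioning, so (a)–(c) hold conditionally. Integrating over $(B,X_B)$ completes the proof. ∎

### A.6. Proof of Theorem 3.3

By (3.1), $\mu^*$ maximizes $F$. It is therefore an interior critical point, it lies in $[c,1-c]^{\mathcal E}$, and it satisfies (L1) with $\kappa=2c_1$.

*Step 1: a deterministic estimate.* Suppose that for some $\delta\in(0,1)$ a point $\nu$ satisfies
$$\|\nabla F(\nu)\|_\infty\le\delta,\qquad F(\nu)\ge F(\mu^*_W,\nu_{W^c})-\delta|W|\quad\text{for }W=\mathcal E\text{ and all stars }W.\tag{A.15}$$
We claim that $\|\nu-\mu^*\|_\infty=O(\delta^{1/4})$.

The case $W=\mathcal E$ and (3.1) give $\|\nu-\mu^*\|_1=O(\delta^{1/2}n^2)$. For a star $W$, the function $z\mapsto F(\nu_W,z)-F(\mu_W^*,z)$ has partial derivatives $O(1/n)$ by (A.2). Its value at $z=\mu^*_{W^c}$ is therefore at least $-C\delta^{1/2}n$. By (3.1), $\|(\nu-\mu^*)_W\|_1=O(\delta^{1/4}n)$. Hence $\|\nabla f(\nu)-\nabla f(\mu^*)\|_\infty=O(\delta^{1/4})$, and the first condition in (A.15) gives the claim.

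If (A.15) holds for the objective of $f_{\theta_0}+tQ$ with $Q$ admissible, then it holds for that of $f_{\theta_0}$ with $\delta+O(|t|)$ in place of $\delta$.

*Step 2: the unpinned model is localized.* Let $f$ be a perturbation of $f_{\theta_0}$, and let $X$ follow its model. By Step 1, it suffices to check (A.15) w.o.p. for the objective of $f$, with $\nu=p=p(X)$ and $\delta=n^{-c}$. The gradient condition follows from Lemma A.1.

Draw an auxiliary set $B''$ with inclusion probability $n^{-1/(8k)}$, and let $\pi=\sigma(\nabla f(\hat x))$ be built from it. This vector depends only on $x_{B''}$. So, given $B''$ and $X_{W^c}$, the formula
$$\rho(x_W)=2^{-|B''\cap W|}\prod_{e\in W\setminus B''}\pi_e^{x_e}(1-\pi_e)^{1-x_e}$$
defines a probability distribution on $\{0,1\}^W$. The ratio $\rho(X_W)/\mathbb P(X_W\mid X_{W^c})$ has mean one. Markov's inequality and the mean-field lower bound for the conditional normalizing constant give, w.o.p.,
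$$\log\rho(X_W)-L^2\le\log\mathbb P(X_W\mid X_{W^c})\le f(X)-f(\mu_W^*,X_{W^c})-H(\mu_W^*).$$
We also have $|B''\cap W|\le2n^{-1/(8k)}|W|$ w.o.p. With Lemma A.2, this gives w.o.p.
$$\log\rho(X_W)=\sum_{e\in W}\big[X_e\,\partial_ef(X)+\log(1-p_e)\big]+O(n^{-c}|W|).$$

The polynomials $|W|^{-1}\sum_{e\in W}x_e\partial_ef(x)$ and $|W|^{-1}[f(x)-f(\mu_W^*,x_{W^c})]$ are spread. By Lemma A.1 we may replace $X$ by $p$ in both, and then replace $\partial_ef(p)$ by $\log(p_e/(1-p_e))$. The result is
$$-H(p_W)\le f(p)-f(\mu_W^*,p_{W^c})-H(\mu^*_W)+O(n^{-c}|W|),$$
which is (A.15). This proves (L2).

Steps 1 and 2 of A.5 now apply with $B=\emptyset$. They give $\mathcal I_*\succeq cn\,\mathrm{Id}$, local asymptotic normality, and
$$\mathcal I_*^{1/2}(\hat\theta^{ML}-\theta_0)=\zeta_*+o_P(1),\qquad\zeta_*:=\mathcal I_*^{-1/2}(T(X)-\nabla\Psi_*(\theta_0))\Rightarrow N(0,\mathrm{Id}).$$

*Step 3: the two information matrices agree.* Fix a deterministic sequence of unit vectors $u$, and let $Q=u\cdot T$. In this step a superscript $B$ marks pinned quantities, and unmarked quantities are unpinned. Extend $a^B,J^B,K^B$ to $\mathcal E$ by zero, extend $D^B$ by the entries of $D$, and put $R^B=((D^B)^{-1}-J^B)^{-1}$. This leaves (2.4) and (A.12) unchanged.

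Work on the $\mathcal G$-measurable event that the pinned model is localized, every star has at most $2\varepsilon n$ pinned dyads, and $\|\mu^B-\mu^*_A\|_\infty=\tilde O(n^{-1/2})$. It holds w.o.p., because both $\mu^B$ and $\mu^*_A$ are close to $p(X)_A$.

By (A.1), moving from $\mu^*$ to $(\mu^B,X_B)$ changes the Hessian of an admissible polynomial by a matrix with entries $O(1/n)$ and row sums $O(\varepsilon)$. The rows of a Hessian indexed by $B$ form a matrix with row sums $O(1)$ and column sums $O(\varepsilon)$. Consequently, with $\|\cdot\|_{\mathrm F}$ the Frobenius norm,
$$\|J^B-J\|=o(1),\qquad\|R^B-R\|=o(1),\qquad\|K^B-K\|_{\mathrm F}^2=o(n).$$
Here we used $\|R\|\le1/(2c_1)$. The triangle sums have partial derivatives $O(1/n)$, and the triangles meeting $B$ contribute $O(\varepsilon n)$ to them. So the last two terms of (2.4) change by $o(n)$ under pinning. Likewise $\tau^B=\tau+o(n)$, with $\tau=O(n)$.

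For the first term of (2.4) we decompose a variance. With $G=\nabla Q(X)$, formula (A.12) and the bound preceding it give, in the pinned model,
$$\mathbb E\big[\|(G-a)_A\|^2\mid\mathcal G\big]\ge\tau^B+\tfrac12\|(a^B-a)_A\|^2-\tilde O(1).$$
By (A.12) in the unpinned model, the left side has mean at most $\tau+\tilde O(1)$. Hence $\|(a^B-a)_A\|^2=o_P(n)$. Also $\mathbb E\sum_{e\in B}a_e^2=\varepsilon\|a\|^2$. It follows that
$$u^\top(\mathcal I_0-\mathcal I_*)u=o_P(\|a\|^2+n)=o_P(u^\top\mathcal I_*u).$$
Put $V=\mathcal I_*^{-1/2}\mathcal I_0^{1/2}$. By polarization, $VV^\top\to\mathrm{Id}$ in probability. With Step 4 of A.5, this proves the claim about $\hat{\mathcal I}$.

*Step 4: the two scores agree.* We have $\zeta_*=V\zeta+s$, where $s=\mathcal I_*^{-1/2}(\nabla\Psi(\theta_0)-\nabla\Psi_*(\theta_0))$ is $\mathcal G$-measurable. Given $\mathcal G$, the vector $V\zeta$ is asymptotically standard normal. So for each $w$,
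$$\mathbb Ee^{iw\cdot\zeta_*}=e^{-\|w\|^2/2}\,\mathbb Ee^{iw\cdot s}+o(1).$$
The left side tends to $e^{-\|w\|^2/2}$, so $s\to0$ in probability. By (A.14),
$$\mathcal I_*^{1/2}(\hat\theta-\theta_0)=(VV^\top)^{-1}V\zeta+o_P(1)=\zeta_*+o_P(1).\qquad∎$$

### A.7. Proof of Proposition 3.1

The objective $F_\alpha$ of $f+\alpha\sum_ex_e$ is supermodular, because the mixed partial derivatives of $f$ are nonnegative. It therefore has a largest maximizer $\mu^\alpha$, which is nondecreasing in $\alpha$ (Topkis, 1978). This maximizer is constant on orbits. By the first-order conditions it tends to $0$ as $\alpha\to-\infty$ and to $1$ as $\alpha\to\infty$.

The sum of its $m$ orbit values is a nondecreasing function of $\alpha$ with total variation at most $m$. Put $\Lambda=1/(2c_1)$. By the Hardy–Littlewood maximal inequality, all $\alpha$ outside a set of measure $Cm/\Lambda$ satisfy
$$\|\mu^{\alpha+t}-\mu^\alpha\|_\infty\le\Lambda|t|\quad\text{for all }t.$$
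Fix such an $\alpha$, and shift it to $0$.

Given $\nu$, let $\nu^t=\nu\wedge\mu^t$. For $0\le s<t$, supermodularity and the optimality of $\mu^s$ for $F_s$ give
$$F_0(\nu^t)-F_0(\nu^s)\le F_0(\nu^t\vee\mu^s)-F_0(\mu^s)\le-s\sum_e(\nu_e^t-\nu_e^s).$$
Sum over a grid in $[0,\infty)$ and let its mesh tend to zero:
$$F_0(\nu)-F_0(\nu\wedge\mu^0)\le-\sum_e\int_0^\infty(\nu_e-\mu_e^t)_+\,dt\le-\frac1{2\Lambda}\sum_e(\nu_e-\mu_e^0)_+^2 .$$
Apply the same argument to $\nu\wedge\mu^0$, with $t\le0$ and with $\wedge$ and $\vee$ exchanged. It gives
$$F_0(\nu\wedge\mu^0)-F_0(\mu^0)\le-\frac1{2\Lambda}\sum_e(\mu_e^0-\nu_e)_+^2 .$$
The sum of the two bounds is (3.1). ∎

### A.8. Proof of Proposition 3.2

Let $F_\theta$ be the unpinned objective of $f_\theta$, and let $\|\theta-\theta_0\|\le r_0$. Every maximizer of $F_\theta$ satisfies (A.15) for $F_{\theta_0}$ with $\delta=O(r_0)$. So it lies in a box of radius $Cr_0^{1/4}$ around $\mu^*$. If $r_0$ is a small enough constant, all these objectives are strictly concave on that box. The maximizer is then the unique critical point $\mu_\theta$ in the box, and $\nabla\ell^{MF}(\theta)=T(X)-T(\mu_\theta)$.

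(a) Formulas (2.2) and (2.3), together with Lemma A.3 for constant $\kappa$, give $b=O(n)$. By (A.8) and (2.4), the derivative of $\nabla\Psi_*(\theta)-T(\mu_\theta)$ is $\tilde O(n)$. Lemma A.6(b) therefore gives, uniformly for $\|h\|\le L/n$,
$$\nabla\ell^{MF}(\theta_0+h)=\mathcal I_*^{1/2}\zeta_*+b-\mathcal I_*h+o(n).$$
Since $\ell^{MF}$ is concave and $cn^2\mathrm{Id}\preceq\mathcal I_*\preceq Cn^2\mathrm{Id}$, the stated expansion follows.

In the stated case of Example 2.1, $J$ has nonnegative entries and $D^{-1}-J$ is positive definite. So $R$ has nonnegative entries, and $R\ge D+DJD$ entrywise. Since $\mu^*\le1/2$, formula (2.2) gives $\nabla\Phi\ge0$. For the two-star statistic, every correction term in (2.3) is then nonnegative. That coordinate of $b$ is at least $\frac12\operatorname{tr}(DJDK)\ge cn$. Hence $\|\mathcal I_*^{-1/2}b\|\ge c$.

(b) Suppose that $\theta$ maximizes $\ell^{MF}$ and $\|\theta-\theta_0\|<r_0$. By uniqueness, $\mu_\theta$ is invariant under the group. The $q$ vectors $\nabla T_j(\mu_\theta)$ are therefore constant on orbits, and so they are linearly dependent. Choose $u\ne0$ with $\nabla(u\cdot T)(\mu_\theta)=0$.

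Then $\mu_\theta$ is a critical point of $F_{\theta+tu}$ for every $t$. It is the maximizer as long as $\|\theta+tu-\theta_0\|\le r_0$. So $\ell^{MF}$ is affine on this chord of the ball. It has a maximum at an interior point of the chord, so it is constant there, and the endpoints are also maximizers. ∎
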